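\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\HH}{\mathbb H}\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathfrak O}\newcommand{\pp}{\mathfrak p}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\mathbf e}\newcommand{\bx}{\mathbf x}\newcommand{\bt}{\mathbf t}
\newcommand{\bL}{\mathbf L}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
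\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Harder's conjecture for ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a primitive form of weight $2k+j-2$ for $\SL_2(\ZZ)$. We prove Harder's congruence, with multiplicities, for the ordinary primes dividing the algebraic part of $L(k+j,f)$, however small they are compared with the weight. The multiplicity carries an explicit correction, which is zero unless $p-1$ divides $j+2$ or $k+j-1$. An example with $p=37$ shows that a correction is necessary. The proof also applies to all primes $p>2k+j-2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Harder's conjecture attaches a congruence for Siegel modular forms of degree two to a prime divisor of a critical $L$-value. Let $k\ge3$, let $j\ge2$ be even, and put $w=2k+j-2$. Let $f\in S_w(\SL_2(\ZZ))$ be a primitive form, and let $\pp$ be a prime ideal of $\QQ(f)$, of residue characteristic $p$, which divides the algebraic part $\bL(k+j,f)$ of $L(k+j,f)$. According to Harder \cite{Ha}, if $\pp$ is ``large'', then some Hecke eigenform $F\in S_{(k+j,k)}(\Sp_2(\ZZ))$ satisfies
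\begin{equation}\tag{H}
L_\ell(X,F,\Sp)\equiv L_\ell(X,f)(1-\ell^{k-2}X)(1-\ell^{k+j-1}X)
\end{equation}
modulo a prime above $\pp$, for every prime number $\ell$. The condition on $\pp$ has been made precise in two ways. In \cite[Conjecture 3.9]{A1} it is $p>w$. In \cite[Conjecture 10.4]{BFG} and \cite[Conjecture 4.2]{GRS} one asks that $f$ be ordinary at $\pp$, that is, $\pp\nmid a(p,f)$. For a fixed $p$, the first version involves finitely many weights and the second infinitely many.

The earlier results known to us concern the first version. Chenevier and Lannes \cite{CL} settled $(k,j)=(10,4)$, and the case $(5,18)$ follows from work of Ibukiyama \cite{Ib} and Ishimoto \cite{Is}. Atobe, Chida, Ibukiyama, Katsurada and Yamauchi \cite{A1} treated $(10,4)$, $(14,4)$ and $(4,24)$ through lifts to degree four. In \cite{A2} they extended this to even $k$ and $j\equiv0\bmod4$, assuming that certain $L$-values and Fourier coefficients are prime to $\pp$. Katsurada and Takeda \cite{KT} obtained a criterion for all $k\ge4$ from Hermitian modular forms (see also \cite{Ta}). It requires $p>w$, a large Galois image, the absence of congruences for $f$, and the indivisibility of $\zeta(-1-j)$, of a Fourier coefficient, and of several invariants of an imaginary quadratic field.

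In this paper we deal with the second version. Let $d(F)$ be the valuation of the modulus of the congruence (H) for $F$, as defined in Section 2.

\begin{theorem}[cf.\ Theorem \ref{main}]\label{intro}
Let $p\ge5$, and suppose that $f$ is ordinary at $\pp$ or that $p>w$. Then
\[
\sum_F d(F)\ \ge\ \ord\bL(k+j,f)-\delta,
\]
where $F$ runs over a basis of Hecke eigenforms of $S_{(k+j,k)}(\Sp_2(\ZZ))$, and
\[
\delta=\begin{cases}\ord(p(j+2))&\text{if $p-1$ divides $j+2$},\\
\ord(p(k+j-1))&\text{if condition {\rm(E)} of Section 2 holds},\\
0&\text{otherwise}.\end{cases}
\]
\end{theorem}

Condition (E) is the conjunction of four coincidences, one of which is $(p-1)\mid(k+j-1)$. Thus (H) holds for every ordinary prime dividing $\bL(k+j,f)$ such that $p-1$ divides neither $j+2$ nor $k+j-1$. It also holds for every such divisor, ordinary or not, with $p>w$. Ordinariness alone is not sufficient: (H) fails for $(k,j)=(3,34)$ at an ordinary prime above $37=w-1$ (Proposition \ref{counter}). We do not know whether the correction is needed in case (E).

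Following Harder, we deduce the congruence from the denominator of an Eisenstein class. We represent the class by a principal part, along Humbert surfaces, of a meromorphic form of weight $(k+j,4-k)$. This amounts to pushing forward coherent classes from products of modular curves, as in \cite{LPSZ}. A principal part is called integral if the wall-crossing terms of its Fourier expansion are integral. With this definition no integral model and no vanishing theorem in characteristic $p$ is needed, and that is why $p$ may be small. We construct a linear form which is integral on integral principal parts. Its value at the Eisenstein class is a product of two twisted $L$-values of $f$, divided by $\zeta(-1-j)L(k+j,f)$, and we show that the two twisted values can be made units simultaneously.

Section 2 fixes the Hecke operators and the $L$-values. Section 3 proves the simultaneous non-vanishing. In Section 4 we introduce principal parts, and in Section 5 we construct and evaluate the linear form. Section 6 shows that the endoscopic classes account for no more than the factor $\zeta(-1-j)$ and the correction $\delta$. The main results and examples are in Section 7.

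\smallskip
{\sc Notation.} We fix $p\ge5$ and an isomorphism $\CC\cong\overline\QQ_p$ which induces $\pp$. We write $\ord$ for the valuation, $\OO$ for the valuation ring and $\FF=\overline\FF_p$ for its residue field. Congruences without a stated modulus are taken in $\FF$, and $a\sim b$ means $a/b\in\OO^\times$. We put $n=w-2$, $\e(x)=\exp(2\pi ix)$ and $\varGamma=\Sp_2(\ZZ)\subset\GL_4(\ZZ)$. The Gauss sum of $\chi$ is $\mathfrak g(\chi)$, the Petersson product is $(\ ,\ )$, and $\bar a$ is the inverse of a residue class $a$. We put
\[
G_a=\tfrac12\zeta(1-a)+\sum_{m\ge1}\sigma_{a-1}(m)\e(m\tau),\qquad G=G_{j+2}.
\]
In Sections 3 to 6 we assume that $f$ is ordinary or $p>w$.

\section{Harder's conjecture}
Let $T(\ell)$ and $T_1(\ell^2)$ be the Hecke operators of degree two, normalized as in \cite[Section 3]{A1}, and put
\[
T'(\ell)=\ell^{3-k}T_1(\ell^2)-\ell^{k+j-3}(\ell^2-1).
\]
Let $\TT$ be the polynomial ring over $\OO$ in the $T(\ell)$ and $T'(\ell)$ for all primes $\ell$, including $p$. An eigenform $F\in S_{(k+j,k)}(\varGamma)$ defines a character $\lambda_F$ of $\TT$, and $L_\ell(X,F,\Sp)$ is the image under $\lambda_F$ of
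\begin{equation}\label{spin}
1-T(\ell)X+(\ell^{k-2}T'(\ell)+2\ell^{w-1})X^2-\ell^{w-1}T(\ell)X^3+\ell^{2w-2}X^4 .
\end{equation}
For normalized eigenforms $g,h$ of level one and weights $w,j+2$, define a character $\lambda_{g,h}$ by
\[
\lambda_{g,h}(T(\ell))=a(\ell,g)+\ell^{k-2}a(\ell,h),\qquad
\lambda_{g,h}(T'(\ell))=a(\ell,g)a(\ell,h).
\]
It sends \eqref{spin} to $L_\ell(X,g)L_\ell(\ell^{k-2}X,h)$. We call it \emph{endoscopic} if $g$ and $h$ are cusp forms. The right-hand side of (H) corresponds to $\lambda_{f,G}$, and we put
\[
d(F)=\min_{\bt\in\TT}\ord\bigl(\lambda_F(\bt)-\lambda_{f,G}(\bt)\bigr).
\]
Then (H) holds for all $\ell$ modulo an element of valuation $d(F)$.

Put $\Lambda(s,f,\chi)=(2\pi)^{-s}\Gamma(s)L(s,f,\chi)$. For $\epsilon=\pm$, let $\Omega_\epsilon$ be a value of least valuation among the $\Lambda(m,f)$ with $2\le m\le w-2$ and $(-1)^{m-1}=\epsilon$. We define
\[
\bL(m,f)=\Lambda(m,f)/\Omega_{(-1)^{m-1}}\in\QQ(f).
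\]
The condition in Theorem \ref{intro} is the following.
\begin{itemize}
\item[(E)] $p-1$ divides $k+j-1$; $\ord\zeta(1-w)>0$; $a(p,f)\equiv1$; and there is an ordinary primitive form $h\in S_{j+2}(\SL_2(\ZZ))$ with $a(\ell,f)\equiv\ell^{k-2}a(\ell,h)$ for all $\ell\ne p$.
\end{itemize}
If $p-1$ divides both $j+2$ and $k+j-1$, then $w\equiv2\bmod(p-1)$ and $\zeta(1-w)\sim1$. So the cases in the definition of $\delta$ are disjoint. By the theorem of von Staudt--Clausen, $\ord\zeta(-1-j)+\delta\ge0$, with equality if $(p-1)\mid(j+2)$.

\begin{lemma}\label{wash}
Let $a\ge1$, and let $\psi$ be a primitive character with $\psi(-1)=(-1)^a$ whose conductor is divisible by $3$. Then $L(1-a,\psi)\in\OO$. If the conductor is a sufficiently large power of $3$, then $L(1-a,\psi)\sim1$ and $(2\pi)^{-a}\Gamma(a)L(a,\psi)\sim1$.
\end{lemma}
\begin{proof}
The first assertion is the classical integrality of $B_{a,\psi}/a$ when the conductor is not a power of $p$. Washington \cite{Wa} proved that, for a fixed odd character $\theta$, the value $L(0,\theta\psi')$ is a unit for almost all $\psi'$ of $3$-power order and conductor. Kummer's congruence compares $L(1-a,\psi)$ with $L(0,\psi\omega^{a-1})$, where $\omega$ is the Teichm\"uller character. The Euler factors at $p$ in it are units for large conductor. The last assertion follows from the functional equation.
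\end{proof}

\section{Twisted $L$-values modulo $p$}
Let $V(R)$ be the module of forms $P(u_1,u_2)$ of degree $n$ over $R$. We identify $P$ with $P(z,1)$, and put $P|\gamma=(cz+d)^nP(\gamma z)$ for $\gamma=\sm abcd$. Let $\cM$ be the $\OO$-module generated by the symbols $\{x,y\}\otimes P$, with $x,y\in\mathbb P^1(\QQ)$ and $P\in V(\OO)$. They are additive in the path, linear in $P$, and subject to
\[
\{\gamma x,\gamma y\}\otimes P=\{x,y\}\otimes P|\gamma\qquad(\gamma\in\SL_2(\ZZ)).
\]
By Manin's trick, every element of $\cM$ has the form $\{0,\infty\}\otimes P$. The involution $z\mapsto-z$ gives $\cM=\cM^+\oplus\cM^-$. A \emph{modular symbol of sign $\epsilon$} is a linear form on $\cM$ vanishing on $\cM^{-\epsilon}$. The Hecke operators are
\[
T_m(\{x,y\}\otimes P)=\sum_\alpha\{\alpha x,\alpha y\}\otimes P|\alpha^*,
\]
where $\alpha$ runs over the integral matrices of determinant $m$ modulo $\SL_2(\ZZ)$ on the left, and $\alpha^*$ is the adjugate.

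A cusp form $g$ of weight $w$ defines $\varphi_g(\{x,y\}\otimes P)=\int_x^ygP\,dz$, with components $\varphi_g^\pm$. We also have the symbol $\varphi_\partial(\{x,y\}\otimes P)=P(u_y)-P(u_x)$ of sign $+$, where $u_x$ is a primitive integral vector representing $x$. It has the Hecke eigenvalues of $G_w$. For a non-trivial primitive character $\chi$ modulo $q=3^r$ and $1\le m\le w-1$, put
\[
\xi_{m,\chi}=\sum_{a\bmod q}\bar\chi(a)\{a/q,\infty\}\otimes(qz-a)^{m-1}.
\]
This element has sign $\chi(-1)(-1)^{m-1}$, and
\begin{equation}\label{twist}
\varphi_g(\xi_{m,\chi})=i^mq^{m-1}\mathfrak g(\bar\chi)\Lambda(m,g,\chi),\qquad\varphi_\partial(\xi_{m,\chi})=0 .
\end{equation}
Let $e=\lim T_p^{N!}$ if $f$ is ordinary, and $e=1$ otherwise. We call an $\FF$-valued modular symbol $\varphi$ \emph{admissible} if $\varphi\circ e=\varphi$ and $\varphi$ is not a multiple of $\varphi_\partial$.

\begin{lemma}\label{nondeg}
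Let $\varphi$ be admissible and let $P_0$ be a monomial. Then $\varphi(\{\infty,\gamma\infty\}\otimes P_0)\ne0$ for some $\gamma\in\Gamma(p)$.
\end{lemma}
\begin{proof}
The map $c(\gamma)=\varphi(\{\infty,\gamma\infty\}\otimes\,\cdot\,)$ is a cocycle of $\SL_2(\ZZ)$ which vanishes at $\sm1101$. The common kernel $V_0\subset V(\FF)$ of the $c(\gamma)$ with $\gamma\in\Gamma(p)$ is a submodule. On $V_0$ the cocycle factors through $\SL_2(\FF_p)$ and vanishes on a Sylow $p$-subgroup, so it is a coboundary. This means that
\begin{equation}\label{cob}
\varphi(\{x,y\}\otimes P)=b_y(P)-b_x(P),\qquad b_{\gamma x}(P)=b_x(P|\gamma)
\end{equation}
for $P\in V_0$ and suitable linear forms $b_x$. Suppose that $P_0\in V_0$.

If $p>w$, then $V(\FF)$ is irreducible, so $V_0=V(\FF)$. The translation invariant form $b_\infty$ is then a multiple of $P\mapsto P(1,0)$. Hence $\varphi$ is a multiple of $\varphi_\partial$, a contradiction.

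Let $f$ be ordinary. If $\det\alpha=p$, then $P|\alpha^*\equiv P(u)L^n$ with $u\in\FF_p^2$ and $L$ a linear form over $\FF_p$. Therefore $V_0$ contains all $P$ which vanish as functions on $\FF_p^2$. We claim that the span of the translates of the function $P_0$ contains the function $u_2^n$. This span is stable under $\GL_2(\FF_p)$, so it contains an eigenvector of the Borel subgroup fixing $\infty$. If $(p-1)\nmid n$, such an eigenvector is a multiple of $u_2^n$ or of the homogeneous function supported on $u_2=0$, and the latter generates all homogeneous functions. If $(p-1)\mid n$, then $P_0$ is a non-constant function on $\mathbb P^1(\FF_p)$. Hence $\sum_tP(u_1+tu_2,u_2)=\bigl(\sum_tP(t,1)\bigr)u_2^n$ is non-zero for some translate $P$. This proves the claim.

Thus $V_0$ contains every $L^n$, and $\varphi\circ T_p$ has the form \eqref{cob} on all of $V(\FF)$, with linear forms $b'_x$ say. We have $b'_\infty(1)=b'_\infty(z+1)-b'_\infty(z)=0$. It follows that $\varphi\circ T_p^2=b'_\infty(z^n)\varphi_\partial$. Since $T_p$ is invertible on $e\cM$, this is again a contradiction.
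\end{proof}

Non-vanishing of twists modulo $p$ goes back to Ash and Stevens \cite{AS}; see \cite{LS} for later work. We need a statement which can be applied to two symbols at once. The use of Galois conjugation in its proof is due to Washington \cite{Wa} and Sinnott \cite{Si}.

\begin{proposition}\label{nonvan}
Let $\varphi$ be admissible of sign $\epsilon$, and let $1\le m\le w-1$. Every infinite arithmetic progression of positive integers contains another one, all of whose terms $r$ have the following property: $\varphi(\xi_{m,\chi})\ne0$ for every primitive $\chi$ modulo $3^r$ with $\chi(-1)=\epsilon(-1)^{m-1}$.
\end{proposition}
\begin{proof}
Let $W\subset V(\FF_p)$ be the $\SL_2(\FF_p)$-module generated by $P_0=u_1^{m-1}u_2^{n-m+1}$. It is stable under $\GL_2(\FF_p)$. For $q=3^r$ and $a\in(\ZZ/q)^\times$, define a linear form on $W$ by
\[
\psi_r(a)(P)=\varphi\bigl(\{a/q,\infty\}\otimes P(qz-a,1)\bigr).
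\]
Let $L,L'$ be primitive integral linear forms with $\det(L,L')=q$ and $L\equiv-aL'\bmod q$. Then $\psi_r(a)(P)$ is the value of $\varphi$ at $P(L,L')$ on the path from the zero of $L$ to that of $L'$. Reversing the path gives the first of the following identities. Passing through the zero of $3^{r-r_0}z-y$ gives the second:
\begin{gather}
\psi_r(-\bar a)(P)=-\psi_r(a)(P(u_2,-u_1)),\label{rev}\\
\psi_r(1+3^{r_0}y)=g_1\psi_{r-r_0}(-3^{r_0}-\bar y)+g_2\psi_{r-r_0}(y).\label{tri}
\end{gather}
Here $3\nmid y$, $0<r_0<r$, and $g_1,g_2\in\GL_2(\FF_p)$ depend only on $r_0$.

For $t\in\ZZ[1/3]/\ZZ$, let $\varphi^t$ be the translate of $\varphi$ by $z\mapsto z+t$. It is invariant under $\sm10c1$ if $c$ is divisible by the square of the denominator of $t$. Suppose that $q'=3^{r'}=q+ca$ with such a $c$. This matrix fixes $0$ and sends $a/q$ to $a/q'$, so
\begin{equation}\label{rec}
\begin{split}
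\psi_{r'}(a+q't)(P)={}&\psi_r(a+qt)\bigl(P(u_1,(cu_1+q'u_2)/q)\bigr)\\
&+\varphi^t\bigl(\{0,\infty\}\otimes(P(q'z-a,1)-P(qz-a,cz+1))\bigr).
\end{split}
\end{equation}
The last term depends only on $t$ and on $a,q,c$ modulo $p$. If $p\mid c$, then \eqref{rec} says that $\psi_{r'}(a+q't)=\psi_r(a+qt)$.

Let $\FF_0$ be a finite field containing the ninth roots of unity and the values of $\varphi$ on integral polynomials. Let $3^s$ be the order of the $3$-part of $\FF_0^\times$. For $r\ge2s$ and a primitive $3^s$-th root of unity $\zeta$, put
\[
\Psi_{r,\zeta}(a)=\sum_{u\bmod3^s}\zeta^u\psi_r\bigl(a(1+3^{r-s}u)\bigr),
\]
and let $D_r(\zeta)$ be the span of these linear forms as $a$ varies. By \eqref{rev}, the matrix $\sm0{-1}10$ carries $D_r(\zeta)$ to $D_r(\zeta^{-1})$.

\emph{Step 1. The forms $\psi_2(1),\psi_2(4),\psi_2(7)$ are not all equal.}
Suppose they are. Let $\varphi_u$ $(u=0,1,2)$ be the pullback of $\varphi$ by $\alpha_u=\sm1u03$, restricted to $W$. These three symbols agree on $\{1/3,\infty\}$ and are permuted by $\Gamma_0(3)$. Since $\Gamma_0(3)$ is generated by $\pm\sm1101$ and $\sm1031$, they agree on $\{\infty,\gamma\infty\}$ for all $\gamma\in\Gamma_0(3)$. So they define the same class in $H^1(\Gamma(3),W^*\otimes\FF)$.

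This class is invariant under the groups $\SL_2(\ZZ)\cap\alpha_u^{-1}\SL_2(\ZZ)\alpha_u$, which generate $\SL_2(\ZZ)$. As $p\nmid24$, it extends to $\SL_2(\ZZ)$, and the extension agrees on $\Gamma^0(3)$ with the class of $\varphi_0$. The group $\SL_2(\ZZ[1/3])$ is the amalgam of $\SL_2(\ZZ)$ and $\alpha_0^{-1}\SL_2(\ZZ)\alpha_0$ over $\Gamma^0(3)$. Hence the class of $\varphi_0$, and so that of $\varphi|_W$, extends to $\SL_2(\ZZ[1/3])$. By Mennicke \cite{Me}, the principal congruence subgroup of level $p$ in this group is the normal closure of $\sm1p01$. The extended class therefore vanishes on it, contrary to Lemma \ref{nondeg}.

\emph{Step 2. For each $\zeta$ there is an $r$ with $D_r(\zeta)\ne0$.}
Take $r_0\ge2s$ with $r_0\equiv2\bmod(p-1)$. By Step 1 and \eqref{rec} with $a=1$, the three forms $\psi_{r_0}(1+3^{r_0-1}u)$ are not all equal. Hence $\Psi_{r_0,\zeta_0}(1)\ne0$ for some primitive $\zeta_0$. Let $3\nmid y$, put $a=1+3^{r_0}y$, and choose $r\ge r_0+2s$ with $3^r\equiv3^{r_0}\bmod pa$. By \eqref{rec} and \eqref{tri},
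\[
0\ne\Psi_{r_0,\zeta_0}(1)=\Psi_{r,\zeta_0}(a)=g_1\Psi_{r-r_0,\zeta_0^{-y}}(-3^{r_0}-\bar y)+g_2\Psi_{r-r_0,\zeta_0^{y}}(y).
\]
So one of the spaces $D_{r-r_0}(\zeta_0^{\pm y})$ is non-zero, and then both are.

\emph{Step 3.} For $d\in\FF_p^\times$ and $a_0=\pm2$, let $g(d,a_0)$ act on linear forms through the substitution $P\mapsto P(u_1,(d-1)u_1/a_0+du_2)$. Given $r\ge2s$, $a_0$ and $M\ge1$, we claim that there is an $M'$ prime to $M$ such that
\begin{equation}\label{move}
g(3^{r'-r},a_0)D_r(\zeta)\subset D_{r'}(\zeta)\qquad\text{for all }r'\ge2s,\ r'\equiv r\bmod M'.
\end{equation}
By Dirichlet's theorem, each class in $(\ZZ/3^r)^\times$ has a representative $\pm\ell\equiv a_0\bmod p$, where $\ell\equiv11\bmod12$ is a prime and $(\ell-1)/2$ is prime to $M$. Then $3$ is a square modulo $\ell$, so its order divides $(\ell-1)/2$. Let $M'$ be the product of these numbers $(\ell-1)/2$. We can now apply \eqref{rec} to all the representatives. Its last term cancels in a difference $\Psi_{r,\zeta}(a_1)-\Psi_{r,\zeta}(a_2)$ with $a_1\equiv a_2\bmod3^s$. Such differences span $D_r(\zeta)$, because $\Psi_{r,\zeta}(a(1+3^{r-s}))=\zeta^{-1}\Psi_{r,\zeta}(a)$. This proves \eqref{move}.

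\emph{Step 4.} Let $\mathcal G(\zeta)$ be the set of $r\ge2s$ for which $\dim D_r(\zeta)$ is maximal. By \eqref{move}, each $r\in\mathcal G(\zeta)$ lies in a progression, with difference divisible by $p-1$, on which $D_r(\zeta)$ is constant. Again by \eqref{move}, $\mathcal G(\zeta)$ meets every progression. Hence every progression contains one which lies in all the sets $\mathcal G(\zeta)$.

Let $r\in\mathcal G(\zeta)$, and take $r_1\in\mathcal G(\zeta)$ with $r_1\equiv r+1\bmod(p-1)$. Apply \eqref{move} with $r'$ in the progression through $r_1$. We get $D_{r_1}(\zeta)=g(3,a_0)D_r(\zeta)$ for both values of $a_0$. So $D_r(\zeta)$ is stable under the non-trivial unipotent element $g(3,2)^{-1}g(3,-2)$. The same holds for $D_r(\zeta^{-1})$, so $D_r(\zeta)$ is also stable under the opposite unipotent subgroup. It is thus a non-zero $\SL_2(\FF_p)$-module, and $\Psi_{r,\zeta}(a)(P_0)\ne0$ for some $a$.

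This number is a linear combination of the $\varphi(\xi_{m,\chi})$ with $\bar\chi(1+3^{r-s})=\zeta$. The terms of the wrong parity vanish, and the remaining characters are conjugate over $\FF_0$. Hence none of the remaining terms vanishes. Letting $\zeta$ vary, we obtain the assertion.
\end{proof}

\begin{corollary}\label{symb}
Let $q_0\ge9$ and $\epsilon=(-1)^{k-1}$.
\begin{itemize}
\item[(1)] There is a primitive $\chi$ of conductor $3^r\ge q_0$, with $\chi(-1)=(-1)^k$, such that $\Lambda(w-1,f,\chi)\Lambda(2k-4,f,\chi)\sim\Omega_+\Omega_-$.
\item[(2)] The $\OO$-span of the $T_m\xi_{k,\chi}$, with $\chi$ even and primitive of conductor $3^r\ge q_0$, contains an element $\xi$ such that $\varphi_g(\xi)=(g,f)/\Omega_{-\epsilon}$ for all $g\in S_w(\SL_2(\ZZ))$.
\end{itemize}
\end{corollary}
\begin{proof}
Put $\varphi^-=\varphi_f^-/\Omega_-$ and $\varphi^+=(\varphi_f^+-c\varphi_\partial)/\Omega_+$, where $c$ is chosen so that $\varphi^+$ vanishes at $\{0,\infty\}\otimes1=-\{0,\infty\}\otimes z^n$. By the definition of $\Omega_\pm$, these symbols are $\OO$-valued and their reductions are admissible. Applying Proposition \ref{nonvan} twice, we get (1) from \eqref{twist}.

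For (2), let $\cM_0=e\cM^\epsilon\cap\ker\varphi_\partial$. It is a direct summand of $\cM$. If the elements $eT_m\xi_{k,\chi}$ did not generate it, Nakayama's lemma would give an admissible symbol killing all of them. This contradicts Proposition \ref{nonvan}. As $e$ is a polynomial in $T_p$, it suffices to find $\xi$ in $\cM_0$.

Let $r_g^\pm(X)$ be the even and odd parts of $\int_0^{i\infty}g(z)(X-z)^ndz$. The period relations imply $r_g^-(1)=0$. Haberland's formula, in the form given in \cite{KZ} and \cite[Section 3]{PP}, states that
\[
\int_0^{i\infty}g(z)\bigl(r_f^\pm(z+1)-r_f^\pm(z-1)\bigr)dz=3\cdot2^{w-1}\eta\,(g,f)
\]
with a fourth root of unity $\eta$ independent of $g$. The polynomial $Q(X)=\varphi^{-\epsilon}(\{0,\infty\}\otimes(X-z)^n)$ is integral, and differs from $r_f^{-\epsilon}/\Omega_{-\epsilon}$ by a multiple of $X^n-1$. Put $\xi_0=\{0,\infty\}\otimes(Q(z+1)-Q(z-1))\in\cM^\epsilon$. Since $r_g^-(1)=0$, the multiple of $X^n-1$ contributes nothing to $\varphi_g(\xi_0)$, and $\varphi_\partial(\xi_0)=Q(-1)-Q(1)=0$. So a unit multiple of $e\xi_0$ has the required property.
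\end{proof}

\section{Principal parts along Humbert surfaces}
\subsection{Setting}
Write $Z=X+iY=\sm\tau zz{\tau'}\in\HH_2$ and $u=(u_1,u_2)$. An element $g=\sm ABCD\in\GSp_2(\QQ)^+$ with similitude $\nu$ acts on $V(\CC)$-valued functions by
\[
(\Phi|g)(Z)(u)=\nu^{k+j-1}\det(CZ+D)^{k-4}\,\Phi(gZ)\bigl(u(CZ+D)^{-1}\bigr).
\]
This is the action of weight $(k+j,4-k)$. It is normalized so that the scalar $\ell$ acts by $\ell^{w-4}$, as it does on $S_{(k+j,k)}(\varGamma)$. If $C=0$, and the rows of $A$ are regarded as linear forms $L_1,L_2$ in $u$, then
\begin{equation}\label{upper}
(\Phi|g)(Z)(u)=\nu^{k-5}(\det A)^{4-k}\,\Phi(gZ)(L_1,L_2).
\end{equation}

Let $h_1,h_2$ be holomorphic modular forms for congruence subgroups, of weights $a_1,a_2\ge0$ with $a_1+a_2=j+2$. We denote by $[h_1,h_2]$ the principal part along $z=0$ of
\[
-\frac{h_1(\tau)h_2(\tau')}{2\pi iz}\,u_1^{k-3+a_1}u_2^{k-3+a_2}.
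\]
For $(\gamma_1,\gamma_2)\in\SL_2(\QQ)^2\subset\Sp_2(\QQ)$ we have $[h_1,h_2]|(\gamma_1,\gamma_2)=[h_1|\gamma_1,h_2|\gamma_2]$. Let $\cP$ be the $\CC$-vector space spanned by the locally finite sums
\[
\sum_{\gamma\in\Delta\backslash\varGamma}[h_1,h_2]|g\gamma,
\]
where $\Delta$ has finite index in $\varGamma\cap g^{-1}\SL_2(\QQ)^2g$ and fixes $[h_1,h_2]|g$. Let $\cP_0$ be the subspace of principal parts of $\varGamma$-invariant meromorphic functions, and put $\overline\cP=\cP/\cP_0$. The double cosets make all these spaces $\TT$-modules.

\begin{proposition}\label{coh}
The space $\overline\cP$ has a submodule $\overline\cP_!$ which is a direct sum of eigenspaces for characters $\lambda_F$ and endoscopic characters. Its codimension is at most $\dim S_w(\SL_2(\ZZ))$ if $k>3$, and at most $\dim S_w(\SL_2(\ZZ))+1$ if $k=3$.
\end{proposition}
\begin{proof}
Let $\mathcal V$ be the automorphic bundle of weight $(k+j,4-k)$, extended canonically to a toroidal compactification $\overline{\mathcal A}_2$ of $\mathcal A_2=\varGamma\backslash\HH_2$. As usual, we work at a neat level and take invariants. Put $(a,b)=(k+j-3,k-3)$, so that $a>b$. By \cite[Theorem VI.5.5]{FC},
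\[
H^1(\overline{\mathcal A}_2,\mathcal V)=\mathrm{gr}_F^{a+2}H^3(\mathcal A_2,\mathbb V_{a,b}).
\]
By Petersen \cite[Theorem 2.1, Remark 2.2, Section 4]{Pe}, the inner cohomology equals the cuspidal cohomology, and its systems of eigenvalues are the $\lambda_F$ and the endoscopic ones. The quotient of $H^1(\overline{\mathcal A}_2,\mathcal V)$ by its inner part is dual to $\mathrm{gr}_F^{b+1}$ of the Eisenstein part of $H^3_c$. By the same theorem, this has dimension $\dim S_w(\SL_2(\ZZ))$, increased by one if $b=0$.

The connecting homomorphism embeds $\overline\cP$ in the analytic cohomology group $H^1(\mathcal A_2,\mathcal V)$, compatibly with $\TT$. It remains to see that the image comes from $H^1(\overline{\mathcal A}_2,\mathcal V)$. Extend the finite map from a product of open modular curves to a morphism $\iota:S\to\overline{\mathcal A}_2$, where $S$ is a blow-up along the boundary of the product of the compact curves. Let $D_S$ and $D$ be the reduced boundaries, and $\omega$ the Hodge bundle. Then $\iota^*D\ge D_S$, $K_S(D_S)\supset\omega^2\boxtimes\omega^2$ and $\iota^*(K_{\overline{\mathcal A}_2}(D))=\omega^3\boxtimes\omega^3$. Moreover $\iota^*\mathcal V$ has the summand $\omega^{a_1+1}\boxtimes\omega^{a_2+1}$. So $h_1\boxtimes h_2$ is a section of $\iota^*(\mathcal V\otimes K_{\overline{\mathcal A}_2}^{-1})\otimes K_S$, and its Gysin image is the required extension.
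\end{proof}

\subsection{Wall-crossing}
We identify a half-integral matrix $T$ with the quadratic form $uT\,{}^tu$, and regard $Y$ and $Z$ as bilinear forms on linear forms. Let $\bx\in\cP$. We call a term of $\bx$ \emph{vertical} if it can be written as $[h_1,h_2]|g$ with $C=0$. Its pole then lies over the \emph{wall} $Y(L_1,L_2)=0$. The vertical terms correspond to pairs of cusps, so there are finitely many walls modulo $\SL_2(\ZZ)$. The poles of the other terms have equations $\det(Z-X_0)=c$, with $X_0$ real and $c$ bounded. Hence they avoid the region $\det Y>c_0$ for some $c_0$.

The quotient of this region by the integral translations is a logarithmically convex Reinhardt domain, hence Stein. So on it $\bx$ is the principal part of a meromorphic function $\Phi$. For $Y$ off the walls, let $c(T,Y)\in V(\CC)$ be the $T$-th Fourier coefficient of $\Phi$ at $Y$. It depends only on the chamber of $Y$. Its jump $J_\bx(T)$ across a wall depends only on $\bx$, $T$ and the wall. We say that $\bx$ is \emph{integral} if all these jumps lie in $V(\OO)$.

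The Fourier expansions of $-\frac1{2\pi i}\sum_{t\in\ZZ}(z+Nt)^{-1}$ for $\mathrm{Im}\,z>0$ and for $\mathrm{Im}\,z<0$ differ by $N^{-1}\sum_{r\in\ZZ}\e(rz/N)$. By \eqref{upper}, the jumps caused by a vertical term and its translates therefore have the following shape:
\begin{equation}\label{shape}
\begin{gathered}
J(T)\in\CC\,L_1^{k-3+a_1}L_2^{k-3+a_2},\qquad T=t_1L_1^2+tL_1L_2+t_2L_2^2,\\
t_1,t_2\ge0,\qquad t_i=0\text{ if }a_i=0 .
\end{gathered}
\end{equation}
In particular $J_\bx(T)=0$ unless $\tr(TY)\ge0$ on the wall.

Up to scalars, $Y=\mathrm{Re}({}^tu\bar u)$ with $u_1/u_2\in\HH_1$. In this way a wall with $\det(L_1,L_2)>0$ becomes the geodesic from the zero of $L_1$ to that of $L_2$. We cross it in the direction of increasing $Y(L_1,L_2)$. The walls, with the coefficients $J_\bx(0)$, form an $\SL_2(\ZZ)$-invariant chain. It defines a class $\partial\bx$ in $\cM\otimes\CC$, which is the first Borel--Moore homology of $\SL_2(\ZZ)\backslash\HH_1$ with coefficients in $V(\CC)$. If $\bx\in\cP_0$, we can take $\Phi$ invariant, and the chain is the boundary of the invariant $2$-chain $c(0,Y)$. So $\partial$ is defined on $\overline\cP$.

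\begin{lemma}\label{hecke}
The algebra $\TT$ preserves integrality. On the chains $J_\bx(0)$, the operators $T(\ell)$ and $T'(\ell)$ act as $T_\ell+\ell^{k-2}+\ell^{k+j-1}$ and $(1+\ell^{j+1})T_\ell$.
\end{lemma}
\begin{proof}
Use the standard coset representatives with $C=0$. For $T(\ell)$ they have $A=1$, $\det A=\ell$ or $A=\ell$, with $\ell^3$, $\ell$ and $1$ choices of $B$. For $T_1(\ell^2)$ they have $\det A=\ell$, $A=\ell$ or $\det(A/\ell)=\ell$, with $\ell^3$, $\ell^2-1$ and $1$ choices. Put
\[
c^\sharp(T,Y)(u)=\sum_{\det A=\ell}c(\ell\,{}^t\!A^{-1}TA^{-1},AY\,{}^t\!A)(u\,{}^t\!A),
\]
where $c$ is zero at matrices which are not half-integral. By \eqref{upper}, the $T$-th coefficients of $\Phi|T(\ell)$ and $\Phi|T'(\ell)$ are
\begin{gather*}
\ell^{k-2}c(\ell T)+c^\sharp(T)+\ell^{k+j-1}c(T/\ell),\\
c^\sharp(\ell T)+\ell^{j+1}c^\sharp(T/\ell)+\ell^{k+j-3}\sum_B\bigl(\e(\tr(TB)/\ell)-1\bigr)c(T).
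\end{gather*}
Here $B$ runs over the symmetric matrices of rank one modulo $\ell$. Both assertions follow.
\end{proof}

\subsection{Two families of principal parts}
For $m\ge1$ put $\cZ_m=\sum[1,G]|g$. The sum is over the pairs $(v_1,v_2)$ in $\ZZ^4$ with symplectic product $m$, taken modulo $\SL_2(\ZZ)$, and $g$ is any element of similitude $m$ with second and fourth rows $v_1,v_2$. This is well defined because $[1,G]$ is fixed by $\SL_2(\QQ)\times\SL_2(\ZZ)$.

\begin{lemma}\label{jumps}
The jumps of $\cZ_m$ are sums over the triples $\pm(L_1,L_2,L_3)$ of integral linear forms with $\det(L_1,L_2)=m$ and $\nu=\det(L_1,L_3)\ge0$. Such a triple contributes $a(\nu,G)L_1^{k-3}L_2^{k+j-1}$ at $T=L_2L_3$ across the wall $Y(L_1,L_2)=0$.
\end{lemma}
\begin{proof}
Write $L_i=x_iu_1+l_iu_2$. The vertical terms have $v_2=(0,0,-l_1,x_1)$ and $v_1=(x_2,l_2,\beta)$, up to a common sign, with $\beta\in\ZZ^2/\ZZ(-l_1,x_1)$. We take $g$ with $C=0$ and with $L_1,L_2$ as the rows of $A$. The factor in \eqref{upper} is $1/m$. The entries $z$ and $\tau'$ of $gZ$ are $(Z(L_1,L_2)+L_1(\beta))/m$ and $(Z(L_2,L_2)+L_2(\beta))/m$. Summing over $\beta$, we find the jump
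\[
L_1^{k-3}L_2^{k+j-1}\sum a(\nu,G)\,\e(Z(L_2,L_3)),
\]
taken over the $(r,\nu)\in\ZZ^2$ for which $L_3=(rL_1+\nu L_2)/m$ is integral.
\end{proof}

\begin{proposition}\label{eis}
Let $g$ run over the primitive forms of weight $w$, together with $G_w$ if $k=3$. There are eigenvectors $\cZ(g)\in\overline\cP$, with characters $\lambda_{g,G}$, such that
\[
\overline\cP=\overline\cP_!\oplus\bigoplus_g\CC\,\cZ(g),\qquad\cZ_m=\sum_ga(m,g)\cZ(g)\quad\text{in }\overline\cP.
\]
Moreover $\ker\partial=\overline\cP_!$, and $\varphi_f(\partial\cZ(f))\sim\zeta(-1-j)\Lambda(k+j,f)$.
\end{proposition}
\begin{proof}
Let $\cZ\subset\cP$ consist of the elements which are locally finite combinations of translates of $[1,G]$. It is stable under $\TT$. Each translate belongs to a non-degenerate plane $\Pi=\QQ v_1+\QQ v_2$. The group $\varGamma$ is transitive on the primitive pairs $(v_1,v_2)$ with given product $m$. Hence the orbits of planes are indexed by $m$, and the stabilizer of $\Pi$ acts on $\Pi\cap\ZZ^4$ through the whole of $\SL_2(\ZZ)$. A combination of translates of $G$ which has level one is a multiple of $G$. So $\cZ$ has a basis indexed by $m$. The $\cZ_m$ are unitriangular with respect to it, and thus form a basis too.

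The chains $J_{\cZ_m}(0)$ are linearly independent, since $\cZ_m$ is the first to involve a wall whose primitive forms $L_1,L_2$ have determinant $m$. By Lemma \ref{hecke}, the polynomial \eqref{spin} vanishes at $X=\ell^{2-k}$ as an operator on $\cZ$, and also on $\partial\cP$. For the characters in $\overline\cP_!$, all its roots have absolute value $\ell^{(1-w)/2}$, by Deligne and, as $j>0$, by Weissauer \cite[Theorem 3.3]{We}. Therefore $\partial\overline\cP_!=0$, and the image $\overline\cZ$ of $\cZ$ in $\overline\cP$ meets $\overline\cP_!$ trivially.

By Lemma \ref{jumps}, $\partial\cZ_m=a(0,G)T_m\xi_*$, where $\xi_*=\{0,\infty\}\otimes z^{k-3}$. For every primitive $g$, the value $\varphi_g(\xi_*)$ is a root of unity times $\Lambda(k+j,g)\ne0$. Also $\varphi_\partial(\xi_*)\ne0$ exactly when $k=3$. So $\dim\partial\cZ$ equals the bound in Proposition \ref{coh}. Hence $\overline\cP=\overline\cP_!\oplus\overline\cZ$ and $\partial$ is injective on $\overline\cZ$. We take for $\cZ(g)$ the eigencomponents of $\cZ_1$.
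\end{proof}

\begin{proposition}\label{lift}
There is an integral $\bx\in\cP$ whose class lies in $c\,\cZ(f)+\overline\cP_!$, where
\[
c\sim\frac{(f,f)}{\Omega_{(-1)^k}\,\zeta(-1-j)\Lambda(k+j,f)} .
\]
\end{proposition}
\begin{proof}
Let $\chi$ be even and primitive modulo a large power $q$ of $3$, and put $N=q^2$. For even $a\ge2$ consider
\[
E_{a,\chi}=1+\frac2{L(1-a,\chi)}\sum_{m\ge1}\sum_{d\mid m}\chi(d)d^{a-1}\e(qm\tau).
\]
This form has character $\chi$ on $\Gamma_0(N)$, and vanishes at the cusps which are not $\Gamma_0(N)$-equivalent to $\infty$. By Lemma \ref{wash} and the $q$-expansion principle, $h_1=E_{2,\bar\chi}$ and $h_2=E_{j,\chi}$ are integral at all cusps. Let $g_b\in\Sp_2(\ZZ[1/3])$ be block diagonal with $A=\sm1{-b/q}01$, and put
\[
\bx_\chi=\sum_{\gamma\in\Delta\backslash\varGamma}[h_1,h_2]|g_1\gamma,\qquad\Delta=g_1^{-1}\Gamma(N)^2g_1 .
\]
In a vertical term, $g_1\gamma=(\gamma_1,\gamma_2)^{-1}g$ with $\gamma_i\in\SL_2(\ZZ)$ and $g\in\Sp_2(\ZZ[1/3])$ block upper triangular. Hence $\bx_\chi$ is integral.

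Modulo the block upper triangular subgroup of $\varGamma$, these terms correspond to the pairs of cusps $(\gamma_1^{-1}\infty,\gamma_2^{-1}\infty)$ of $\Gamma(N)$. Only those with $\gamma_i\in\Gamma_0(N)$ contribute to $\partial\bx_\chi$, and for them we may suppose that $\gamma_i\equiv\mathrm{diag}(t_i,\bar t_i)\bmod N$. Then $g_b^{-1}(\gamma_1,\gamma_2)g_1\in\varGamma$ for $b\equiv t_1\bar t_2\bmod q$. So the term can be taken to be $\bar\chi(b)[h_1,h_2]|g_b$. Each class $\pm b$ occurs equally often, and we conclude that $\partial\bx_\chi$ is $\xi_{k,\chi}$ times a unit of $\ZZ[1/6]$.

By Lemma \ref{hecke}, the element $\xi$ of Corollary \ref{symb} (2) is therefore $\partial\bx$ for some integral $\bx$. It is killed by $\varphi_\partial$ and by $\varphi_g$ for all primitive $g\ne f$. The assertion follows from Proposition \ref{eis}.
\end{proof}

\section{Fourier--Jacobi coefficients of principal parts}
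In this section $\chi$ is a primitive character with $\chi(-1)=(-1)^k$, whose conductor $q$ is a sufficiently large power of $3$. We put $M=q^2$. We consider the forms
\[
T=tu_1^2+\mu u_1u_2+Mu_2^2,\qquad D=\mu^2-4tM,
\]
modulo the substitution $u_2\mapsto u_1+u_2$. A class is determined by $D$ and $\mu\bmod2M$.

\subsection{An Eisenstein series of half-integral weight}
Put $\theta_\mu(\tau,z)=\sum_{r\equiv\mu\,(2M)}\e(r^2\tau/4M+rz)$. Let $(E_\mu)$ be the vector valued Eisenstein series of weight $k-3/2$, with the multiplier of $(\theta_\mu(\tau,0))$, whose constant term is $\chi(y)$ at $\mu=2qy$ and $0$ elsewhere. For $k=3$ it is defined by Hecke's summation. Write $E_\mu=\sum_TC(T)\e(D\tau/4M)$. The theta transformation formula and the Lipschitz formula give, for $D>0$ and $s=k-2$,
\begin{equation}\label{coef}
C(T)=\frac{(-2\pi i)^s\Gamma(s)}{M^s\Gamma(2s)}D^{s-1/2}K(T,s),\qquad K(T,s)=\sum_{c\ge1}\frac{K_c(T)}{c^{s+1}},
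\end{equation}
where
\[
K_c(T)=\sum_{d\in(\ZZ/c)^\times}\ \sum_{y\bmod qc}\chi(y)\,\e\Bigl(\frac{y\mu}{qc}-\frac{\bar dy^2+dt}c\Bigr).
\]

\begin{lemma}\label{half}
The series $(E_\mu)$ is holomorphic, and $C(T)\in\OO$ for all $T$.
\end{lemma}
\begin{proof}
Put $Q(y)=qy^2-\mu y+qt$, which has discriminant $D$, and let $R_c$ be Ramanujan's sum. For $3\nmid c$ the Chinese remainder theorem gives
\[
K_{3^ic}=K_{3^i}\,\chi(c)\sum_{y\bmod c}R_c(Q(y)).
\]
For $i\ge1$, replace $y$ by $dy$ in $K_{3^i}$ and sum over $d$. This shows that $K_{3^i}$ is a multiple of the integral of $\chi(y)\bar\chi(Q(y)/3^i)$ over the $y\in\ZZ_3^\times$ with $|Q(y)|=3^{-i}$. For large $i$, this set is a union of small annuli around the roots of $Q$. The integral then vanishes, because $\chi$ and $\chi^2$ are non-trivial. So the factor of $K(T,s)$ at $3$ is a polynomial in $3^{-s}$ over $\OO$.

The other factors are the twists by $\chi$ of those in \cite[Section 2]{EZ}. If $D=D_0\mathfrak f^2\ne0$ with $D_0$ fundamental, and $\psi=\chi\cdot(\frac{D_0}{\cdot})$, their product is
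\[
\frac{L(s,\psi)}{L(2s,\chi^2)}\sum_{d\mid\mathfrak f}\boldsymbol\mu(d)\psi(d)d^{-s}\sum_{d'\mid\mathfrak f/d}\chi^2(d')d'^{\,1-2s},
\]
where $\boldsymbol\mu$ is the M\"obius function. For $D=0$ it is $L(2s-1,\chi^2)/L(2s,\chi^2)$. All these functions are holomorphic at $s=1$, so Hecke's summation produces no non-holomorphic term when $k=3$. Let $D>0$ and $s=k-2$. By the functional equation and Lemma \ref{wash}, $C(T)$ is a unit times $L(1-s,\bar\psi)$ times $\mathfrak f^{2s-1}$ times the finite sum above. This lies in $\OO$.
\end{proof}

\subsection{The linear form}
For real $\lambda$, let $\mathfrak l_\lambda$ be the geodesic $Y_{12}=\lambda Y_{11}$. It is parametrized by the height $h=\det Y/Y_{11}^2$. For large $h$ the only walls are certain $\mathfrak l_\lambda$, finite in number modulo $\lambda\mapsto\lambda+1$. On $\mathfrak l_{-\mu/2M}$ we have
\begin{equation}\label{trace}
\tr(TY)=Y_{11}(Mh-D/4M).
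\end{equation}
For $\bx\in\cP$, let $J^*_\bx(T)$ be the sum of the jumps $J_\bx(T)$, evaluated at $u=(0,1)$, which are met when $h$ increases from $0$ to $\infty$ on $\mathfrak l_{-\mu/2M}$. Only finitely many walls cross this geodesic. By \eqref{shape} and \eqref{trace}, $J^*_\bx(T)=0$ for large $D$.

Let $b_\bx(\lambda)$ be a piecewise polynomial function of period one which changes by the polynomial $J_\bx(u_1^2)(1,\lambda)$ at each wall $\mathfrak l_{\lambda_0}$. At $\lambda_0$ itself we take the mean of the two limits. Such a function can be built from Bernoulli polynomials, and is unique up to an additive constant. We define
\[
\cR(\bx)=\sum_{T:\,D\ge0}C(T)J^*_\bx(T)+q^n\sum_{y\in(\ZZ/q)^\times}\chi(y)\,b_\bx(\bar y/q).
\]

\begin{proposition}\label{func}
The linear form $\cR$ takes values in $\OO$ on integral principal parts, and vanishes on $\cP_0$.
\end{proposition}
\begin{proof}
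Let $\bx$ be integral. The first sum lies in $\OO$ by Lemma \ref{half}. There is a polynomial $\beta$ such that $b_\bx-\beta$ is piecewise in $\OO[\lambda]$. Represent each class $\bar y$ by an integer divisible by $p^N$. Then $\sum\chi(y)\beta(\bar y/q)$ tends $p$-adically to $\beta(0)\sum\chi(y)=0$ as $N\to\infty$. Hence the second sum lies in $\OO$ as well.

Now let $\bx$ be the principal part of a $\varGamma$-invariant $\Phi$. Then
\begin{equation}\label{equiv}
c({}^tUTU,Y)(u)=c(T,UY\,{}^tU)(u\,{}^tU)\qquad(U\in\SL_2(\ZZ)).
\end{equation}
By \eqref{shape}, $c(T,Y)$ is constant on the convex region $\tr(TY)<0$. Koecher's argument shows that the constant is zero. Indeed, fix $Y$ off the walls. The left side of \eqref{equiv} is $O(\exp(2\pi\tr({}^tUTUY)))$, and we can let $U$ tend to infinity in such a way that this trace is at most a negative multiple of $\|U\|^2$.

Write $c(T,\lambda)$ for $c(T,Y)$ at a high point of $\mathfrak l_\lambda$, taking the mean of the two sides on a wall. Put $c^+(T)=c(T,-\mu/2M)(0,1)$. If $D>0$, then $c^+(T)=J^*_\bx(T)$ by \eqref{trace}. We may take $b_\bx(\lambda)=c(u_1^2,\lambda)(1,\lambda)$. If $T=(yu_1+qu_2)^2$ with $3\nmid y$, apply \eqref{equiv} to a matrix $U$ with first row $(y,q)$. It gives $c^+(T)=J^*_\bx(T)+q^nb_\bx(\bar y/q)$. Therefore
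\begin{equation}\label{pair}
\cR(\bx)=\sum_{D\ge0}C(T)c^+(T).
\end{equation}

The coefficient $\phi(\tau,z)$ of $\e(M\tau')$ in $\Phi(Z)(0,1)$ is a meromorphic Jacobi form of weight $4-k$ and index $M$, with at most simple poles. We pass to its finite part, in the spirit of \cite{Zw} and \cite{DMZ}. With $v=\mathrm{Im}\,\tau$, put
\[
H_\mu(\tau)=2\sqrt{Mv}\int_0^1\!\!\int_0^1\phi(\tau,\lambda\tau+x)\,\overline{\theta_\mu(\tau,\lambda\tau+x)}\,e^{-4\pi M\lambda^2v}\,d\lambda\,dx .
\]
The integral converges, and $(H_\mu)$ transforms with weight $7/2-k$ and the multiplier dual to that of $(E_\mu)$. Unfolding $\theta_\mu$, we get
\[
H_\mu(\tau)=\sum_t\e(-D\tau/4M)\cdot2\sqrt{Mv}\int_{\mathbb R}c(T,\lambda)(0,1)\,e^{-4\pi Mv(\lambda+\mu/2M)^2}d\lambda .
\]
On a wall $\mathfrak l_\lambda$ one of the two linear forms, say $L_1$, is a multiple of $u_1$. By \eqref{shape}, $c(T,\lambda)(0,1)$ can jump there only if $k=3$ and $a_1=0$. In that case $L_2$ divides $T$, so $\lambda+\mu/2M=\pm\sqrt D/2M$, and the jumps are bounded. Hence
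\[
H_\mu(\tau)=\sum_tc^+(T)\e(-D\tau/4M)+\sum_{D>0}c^-(T)\,\Gamma(\tfrac12,\pi Dv/M)\,\e(-D\tau/4M),
\]
where $c^-(T)$ is bounded, and is zero if $k>3$. So $(H_\mu)$ is a harmonic weak Maass form whose shadow is a cusp form. By \cite[Proposition 3.5]{BF}, the sum \eqref{pair} is the Petersson product of $(E_\mu)$ with this cusp form, which is zero.
\end{proof}

\subsection{The value at the Eisenstein class}
Put $G_\chi=\sum_{m\ge1}\chi(m)a(m,G)\e(m\tau)$, and let $\Gamma_\infty$ be the stabilizer of $\infty$ in $\SL_2(\ZZ)$. The next computation is modelled on Kohnen's identity between Kloosterman sums and Sali\'e sums \cite{Ko}.

\begin{proposition}\label{gen}
We have
\[
\sum_{m\ge1}\cR(\cZ_m)\e(m\tau)=\kappa\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\ZZ)}G_\chi|_w\gamma,\qquad
\kappa=\frac{2q^n\mathfrak g(\bar\chi)\Gamma(k-2)L(k-2,\chi)}{(-2\pi i)^{k-2}},
\]
with Hecke's summation if $k=3$.
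\end{proposition}
\begin{proof}
\emph{The second sum in $\cR$.} The triples with $L_2L_3=u_1^2$ are $L_2=L_3=u_1$ and $L_1=x_1u_1-mu_2$. So $b_{\cZ_m}$ changes by $a(m,G)(x_1-m\lambda)^{k-3}$ when $\lambda$ decreases through $x_1/m$. Thus
\[
b_{\cZ_m}(\lambda)=a(m,G)\,\Gamma(k-2)\sum_{t\ne0}(-2\pi it)^{2-k}\e(tm\lambda).
\]
Its contribution to the generating series is $\kappa G_\chi$, which is the term $\gamma=1$.

\emph{The first sum in $\cR$.} Take a triple as in Lemma \ref{jumps}, with $L_i=x_iu_1+l_iu_2$, $l_2l_3=M$ and $l_2>0$. Put $r=x_3l_2-x_2l_3$, so that $D=r^2$ and $mL_3=rL_1+\nu L_2$. On $\mathfrak l_{-\mu/2M}$ we have
\[
\frac{Y(L_1,L_2)}{Y_{11}}=l_1l_2h-\frac r{4l_3}\Bigl(\frac m{l_2}+\frac\nu{l_3}\Bigr).
\]
So the wall is crossed exactly when $rl_1>0$. The triple then contributes $\sgn(r)a(\nu,G)l_1^{k-3}l_2^{k+j-1}$ to $J^*(T)$. The triples with $r<0$ contribute to $\cR$ the same amount as those with $r>0$. We have $l_3m=l_1r+l_2\nu$, and $x_1$ is an integer if and only if $l_3$ divides $\nu+x_3l_1$. Detecting this condition by additive characters, we find that the generating series of the first sum is
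\begin{equation}\label{first}
2\sum_\alpha l_2^{k+j-1}l_3^{-1}G(\alpha\tau)\,\sigma_\alpha(\tau,k-2).
\end{equation}
Here $\alpha=\sm{l_2}b0{l_3}$ runs over $l_2l_3=M$ and $b\bmod l_3$, and
\[
\sigma_\alpha(\tau,s)=\frac{(-2\pi i)^s\Gamma(s)}{M^s\Gamma(2s)}\sum_{l\ge1}l^{s-1}\sum_xr^{2s-1}K(L_2L_3,s)\,\e\bigl(l(x_3\,\alpha\tau-x_2\tau)\bigr).
\]
The inner sum is over the $x=(x_2,x_3)\in\ZZ^2/\ZZ(l_2,l_3)$ with $r>0$. We compute $\sigma_\alpha$ for large $\mathrm{Re}(s)$.

In $K_c(L_2L_3)$ we have $t=x_2x_3$ and $\mu=x_2l_3+x_3l_2$. Insert
\[
\e(-dx_2x_3/c)=c^{-1}\sum_{\eta_2,\eta_3\bmod c}\e\bigl((\bar d\eta_2\eta_3+\eta_2x_2+\eta_3x_3)/c\bigr).
\]
Put $\xi_2=(\eta_2+l_3y/q)/c$, $\xi_3=(\eta_3+l_2y/q)/c$ and $I=l_2\eta_2+l_3\eta_3+2qy$. Translating $(\eta_2,\eta_3,y)$ by $(l_3,l_2,-q)$ fixes $\xi_2$ and $\xi_3$, and adds $I$ to $\eta_2\eta_3-y^2$. Summing over these translations, we get
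\[
K_c(L_2L_3)=\sum_{y=0}^{q-1}\ \sum_{\eta\bmod c,\ c\mid I}\chi(y)R_c(\eta_2\eta_3-y^2)\,\e(\xi_2x_2+\xi_3x_3).
\]
If $l_2\omega_2+l_3\omega_3\in\ZZ$ and $\mathrm{Im}\,\omega_2<0$, the Lipschitz formula gives
\[
\sum_xr^{2s-1}\e(\omega_2x_2+\omega_3x_3)=\frac{\Gamma(2s)\,l_3^{2s}}{(-2\pi i)^{2s}}\sum_{\omega'}(-\omega_2')^{-2s},
\]
where $\omega'$ runs over the elements of $\omega+\ZZ^2$ with $l_2\omega'_2+l_3\omega_3'=0$. Apply this to $\omega=(\xi_2-l\tau,\ \xi_3+l\,\alpha\tau)$, and collect the terms with $cl=N$. The sum $\sum_{c\mid N}R_c(a)$ is $N$ if $N\mid a$ and $0$ otherwise. Hence
\begin{equation}\label{salie}
\sigma_\alpha(\tau,s)=\frac{\Gamma(s)\,l_3^{2s}}{(-2\pi iM)^s}\sum_{y=0}^{q-1}\chi(y)\sum_{N,\eta}N^s(N\tau-\eta_2-l_3y/q)^{-2s},
\end{equation}
where $N\ge1$ and $\eta\in\ZZ^2$ satisfy $I+Nb=0$ and $N\mid\eta_2\eta_3-y^2$.

These conditions say that $\beta=\sm{\eta_3}*{-N}{\eta_2}$ is an integral matrix with $\det\beta=y^2$ and $\tr(\alpha^*\beta)=-2qy$. Equivalently, $\beta$ is integral and $\alpha^*\beta+qy$ is nilpotent. Write
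\[
\alpha^*\beta+qy=\gamma^{-1}\sm0t00\gamma,\qquad t\ge1,\quad\gamma=\sm**cd\in\Gamma_\infty\backslash\SL_2(\ZZ),\quad c>0 .
\]
Comparing the lower rows, we see that the summand in \eqref{salie} is $l_2^st^{-s}(c\tau+d)^{-2s}$. The integrality of $\beta$ means that $\alpha\gamma^{-1}\sm{-qy}t0{-qy}\equiv0\bmod M$. For $3\nmid y$, this holds exactly when $\alpha\gamma^{-1}\in\SL_2(\ZZ)\sm q{b'}0q$ and $t\equiv b'y\bmod q$. Define $\varepsilon$ to be $\bar\chi(b')$ on this coset, and $0$ on the cosets not of this form. Summing over $y$ and $t$, we obtain
\[
\sigma_\alpha(\tau,s)=\frac{\Gamma(s)L(s,\chi)\,l_3^s}{(-2\pi i)^s}\sum_{\gamma,\ c>0}\varepsilon(\alpha\gamma^{-1})(c\tau+d)^{-2s}.
\]
The Fourier coefficients on both sides continue holomorphically to $s=k-2$. There the last sum becomes the non-constant part of an Eisenstein series of weight $2k-4$. It is holomorphic even for $k=3$, because $\sum\bar\chi(b')=0$.

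Finally, $l_2^{k+j-1}l_3^{k-3}=M^{k+j-1}l_3^{-j-2}$, and
\[
\sum_\alpha\varepsilon(\alpha\gamma^{-1})\,l_3^{-j-2}G(\alpha\tau)=q^{-j-2}\mathfrak g(\bar\chi)\,G_\chi|_{j+2}\gamma .
\]
So \eqref{first} equals $\kappa\sum_{c>0}G_\chi|_w\gamma$.
\end{proof}

\begin{corollary}\label{value}
The character $\chi$ can be chosen so that $\cR(\cZ(f))\sim\Omega_+\Omega_-/(f,f)$.
\end{corollary}
\begin{proof}
By Propositions \ref{eis} and \ref{func}, $\cR(\cZ(f))$ is the coefficient of $f$ in the series of Proposition \ref{gen}. By Rankin's method and analytic continuation, it equals
\[
\frac\kappa{(f,f)}\cdot\frac{\Gamma(w-1)}{(4\pi)^{w-1}}\cdot\frac{L(w-1,f,\chi)L(2k-4,f,\chi)}{L(2k-4,\chi^2)}.
\]
By Lemma \ref{wash}, this is a unit times $\Lambda(w-1,f,\chi)\Lambda(2k-4,f,\chi)/(f,f)$. Now apply Corollary \ref{symb} (1).
\end{proof}

\section{Congruence with endoscopic eigenvalues}
We use the following property of the diamond operators, due to Katz \cite{Ka}. Let $\sum_a\phi_a$ be a finite sum of $p$-adic modular forms of level one, with $\phi_a$ of weight $a$. If its Fourier coefficients lie in $\OO$, then so do those of $\sum_at^a\phi_a$ for every $t\in\ZZ_p^\times$. Regarding a constant term as a form of weight $0$, we get two consequences (cf.\ \cite{Se}).
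\begin{itemize}
\item[(K1)] Suppose that all the weights are congruent to some $a\not\equiv0\bmod(p-1)$. If the non-constant coefficients of the sum are integral, then so is its constant term.
\item[(K2)] If the non-constant coefficients of a cusp form of weight $a$ are congruent to those of $G_a$, then $(t^a-1)\zeta(1-a)\equiv0$ for all $t$. Hence $(p-1)\nmid a$ and $\ord\zeta(1-a)>0$.
\end{itemize}

\begin{proposition}\label{endo}
There is an element $\bt_0\in\TT$, killed by all endoscopic characters, such that $\ord\lambda_{f,G}(\bt_0)\le\ord\zeta(-1-j)+\delta$.
\end{proposition}
\begin{proof}
An endoscopic character which is not congruent to $\lambda_{f,G}$ kills some element at which $\lambda_{f,G}$ is a unit. So we need only deal with the set $\Sigma$ of pairs of cusp forms $(g,h)$ with $\lambda_{g,h}\equiv\lambda_{f,G}$. We may suppose that $\Sigma$ is not empty.

Let $\cX$ consist of $f$, $G$ and the forms occurring in $\Sigma$. Let $\chi_p$ be the cyclotomic character. To a form $g\in\cX$ of weight $w$ we attach its Galois representation $\rho_g$, and to a form $h\in\cX$ of weight $j+2$ we attach $\rho_h\otimes\chi_p^{k-2}$. All these have determinant $\chi_p^{w-1}$. Let $\mathcal B$ be the $\OO$-span of the traces of Galois elements, viewed as functions on $\cX$. It is a ring, because
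\[
\tr(A)\tr(B)=\tr(AB)+\det(B)\tr(AB^{-1}).
\]
By Chebotarev's theorem it is spanned by the traces of Frobenius elements. Hence for each $\eta\in\mathcal B$ there is a linear combination $\bt$ of the $T(\ell)$ with $\lambda_{g,h}(\bt)=\eta(g)+\eta(h)$ for $g,h\in\cX$. It therefore suffices to find $\eta\in\mathcal B$, supported on $\{G\}$, with $\ord\eta(G)\le\ord\zeta(-1-j)+\delta$.

Let $\cX_0\subset\cX$ consist of the forms whose representation has semisimplified reduction $\bar\chi_p^{k-2}\oplus\bar\chi_p^{k+j-1}$. Its characteristic function lies in $\mathcal B$, so we restrict all functions to $\cX_0$. Every member of $\cX_0$ is ordinary. If $f$ is ordinary, this follows from the eigenvalues of $T(p)$ and $T'(p)$. If $p>w$, it follows from Fontaine's theorem that a non-ordinary eigenform of weight at most $p+1$ has irreducible reduction \cite[Theorem 2.6]{Ed}.

On a decomposition group at $p$, the representation of a member of $\cX_0$ thus has two characters $\theta,\theta'$. Their reductions on inertia are $\bar\chi_p^{k-2}$ and $\bar\chi_p^{k+j-1}$, which differ at some $\sigma_0$ because $j+1$ is odd. By Hensel's lemma, $\theta(\sigma_0)$ and $\theta'(\sigma_0)$ lie in $\mathcal B$. Hence so does
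\[
\theta(\sigma)=\frac{\tr(\sigma\sigma_0)-\theta'(\sigma_0)\tr(\sigma)}{\theta(\sigma_0)-\theta'(\sigma_0)}.
\]
For a form of weight $j+2$, the character $\theta\chi_p^{2-k}$ is unramified, and its value at Frobenius is the unit root.

Suppose that $\cX_0$ contains a form $g$ of weight $w$. Its characters on inertia are $1$ and $\chi_p^{w-1}$. So we are in one of the following cases:
\begin{itemize}
\item[(a)] $(p-1)\mid(k-2)$; then $w\equiv j+2\bmod(p-1)$, and $\theta$ is unramified at $g$;
\item[(b)] $(p-1)\mid(k+j-1)$; then $\theta=\chi_p^{w-1}$ on inertia at $g$.
\end{itemize}
In both cases $g$ is congruent to $G_w$, so $a(p,g)\equiv1$ and $\ord\zeta(1-w)>0$ by (K2). We may suppose that $g$ belongs to a pair $(g,h)\in\Sigma$. Indeed, if $f\in\cX_0$, then the determinants show that every pair in $\Sigma$ lies in $\cX_0$. Then $a(p,f)\equiv1$, $h$ is ordinary, and $a(\ell,f)\equiv\ell^{k-2}a(\ell,h)$ for $\ell\ne p$. Thus (b) implies (E).

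If $(p-1)\mid(j+2)$, then (a) and (b) would give $w\equiv0$ and $w\equiv2\bmod(p-1)$. Both contradict $\ord\zeta(1-w)>0$. By (K2), $\cX_0$ contains no cusp form of weight $j+2$ either. So $\cX_0=\{G\}$, and we are done.

Let $(p-1)\nmid(j+2)$. Let $\cX_1$ be the set of members of $\cX_0$ of weight $j+2$ in case (b), and put $\cX_1=\cX_0$ otherwise. A member of $\cX_1$ has weight $w-2i\equiv j+2\bmod(p-1)$, where $\theta=\chi_p^i$ on inertia. The values of $\theta$ show that the functions $\ell^i$ $(\ell\ne p)$ and the unit root lie in the restriction of $\mathcal B$ to $\cX_1$. Hence so do all the non-constant Fourier coefficients of the ordinary $p$-stabilizations. By (K1) and duality, the constant term is an $\OO$-linear combination of these. This gives $\eta\in\mathcal B$ which vanishes on $\cX_1\setminus\{G\}$ and satisfies $\eta(G)\sim\zeta(-1-j)$.

This finishes the proof except in case (b). There we multiply $\eta$ by $\theta(\sigma)-(1+p)^{w-1}$, where $\sigma$ lies in inertia and $\chi_p(\sigma)=1+p$. This factor vanishes on $\cX_0\setminus\cX_1$, and has valuation $\ord(p(k+j-1))=\delta$ at $G$.
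\end{proof}

\section{Main results}
\begin{theorem}\label{main}
Let $k\ge3$, let $j\ge2$ be even, and let $f$ be a primitive form of weight $w=2k+j-2$. Let $\pp$ lie above $p\ge5$, and suppose that $f$ is ordinary at $\pp$ or that $p>w$. If $\bt\in\TT$ annihilates $S_{(k+j,k)}(\Sp_2(\ZZ))$, then
\[
\ord\lambda_{f,G}(\bt)\ge\ord\bL(k+j,f)-\delta .
\]
Consequently $\sum_Fd(F)\ge\ord\bL(k+j,f)-\delta$.
\end{theorem}
\begin{proof}
Take $\bx$, $\cR$ and $\bt_0$ as in Proposition \ref{lift}, Corollary \ref{value} and Proposition \ref{endo}. The operator $\bt_0\bt$ kills $\overline\cP_!$. Hence
\[
\cR(\bx|\bt_0\bt)=\lambda_{f,G}(\bt_0\bt)\,c\,\cR(\cZ(f))\sim\frac{\lambda_{f,G}(\bt_0)\,\lambda_{f,G}(\bt)}{\zeta(-1-j)\,\bL(k+j,f)} .
\]
The left side lies in $\OO$ by Lemma \ref{hecke} and Proposition \ref{func}. This proves the first assertion. For the second, choose $\bt_F$ realizing $d(F)$, and take $\bt=\prod_F(\bt_F-\lambda_F(\bt_F))$.
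\end{proof}

\begin{corollary}
Suppose that $\pp$ divides $\bL(k+j,f)$. Then some eigenform $F\in S_{(k+j,k)}(\Sp_2(\ZZ))$ satisfies {\rm(H)} for all $\ell$ in each of the following cases:
\begin{itemize}
\item[(1)] $f$ is ordinary at $\pp$, $p-1$ does not divide $j+2$, and {\rm(E)} does not hold;
\item[(2)] $p>w$.
\end{itemize}
If this $F$ is unique up to a constant, then {\rm(H)} holds modulo the full power of $\pp$ dividing $\bL(k+j,f)$.
\end{corollary}

The hypothesis of \cite[Conjecture 3.9]{A1} implies that $\pp$ divides $\bL(k+j,f)$, so that conjecture is contained in case (2).

We end with examples in which $p<w$. Let $\varphi$ be a multiple of $\varphi_f^+$ which is integral and has non-zero reduction. Put $r_i=\varphi(\{0,\infty\}\otimes z^i)$ and $S=\sum_{b=1}^{p-1}\varphi(\{b/p,\infty\}\otimes1)$. For $i$ divisible by $p-1$, the definition of $T_p$ gives
\begin{equation}\label{ex}
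a(p,f)\,r_i\equiv\begin{cases}S+r_i&\text{if $i=0$ or $i=n$},\\S&\text{if }0<i<n.\end{cases}
\end{equation}

\begin{corollary}
Suppose that $k>3$ and $a(p,f)\equiv1$. Suppose also that $p-1$ divides $k+j-1$ but not $j+2$, and that $p$ does not divide the numerator of $\zeta(1-w)$. Then {\rm(H)} holds for some eigenform $F$.
\end{corollary}
\begin{proof}
By \eqref{ex}, $S\equiv0$, and then $r_{k+j-1}\equiv0$. By (K2), $\varphi$ is not congruent to a multiple of $\varphi_\partial$, so some $r_i$ with $0<i<n$ is a unit. Hence $\ord\bL(k+j,f)>0=\delta$.
\end{proof}

For instance, Ramanujan's function satisfies $\tau(23)\equiv1\bmod23$, and $\Delta$ is congruent modulo a prime above $23$ to a primitive form of weight $34$. Taking $(k,j)=(13,10)$, we get an eigenform $F\in S_{(23,13)}(\Sp_2(\ZZ))$ such that
\[
\lambda_F(T(\ell))\equiv\tau(\ell)+\ell^{11}+\ell^{22}
\]
modulo a prime above $23$, for all $\ell$.

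\begin{proposition}\label{counter}
Let $(k,j)=(3,34)$. There are a primitive form $f$ of weight $38$ and an ordinary prime $\pp$ above $37$ which divides $\bL(37,f)$, although $S_{(37,3)}(\Sp_2(\ZZ))=0$. Thus $\delta$ cannot be omitted from Theorem \ref{main}.
\end{proposition}
\begin{proof}
The newform of the elliptic curve $y^2+y=x^3-x$ has level $37$, and its $37$-th coefficient is $-1$. The spaces $S_2(\Gamma_0(37))$ and $S_{38}(\SL_2(\ZZ))$ have the same reduction modulo $37$ by \cite{Se}. So there is an $f$ of weight $38$ with $a(37,f)\equiv-1$. Here $n=p-1$, and \eqref{ex} gives $-2r_0\equiv S\equiv-2r_n$. Since $r_n=-r_0$, both are congruent to zero. Some other $r_i$ is therefore a unit, and $\ord\bL(37,f)>0$. On the other hand, $S_{(3+j,3)}(\Sp_2(\ZZ))=0$ for $j<36$ by \cite[Section 2.1]{Pe}.
\end{proof}

\begin{remark}
(1) For $p<w$ the ordinariness of $f$ cannot be dropped either. We have $\Lambda(8,\Delta)/\Lambda(10,\Delta)=25/48$, so $\ord\bL(8,\Delta)=2\ord5>\delta$ for $p=5$ and $(k,j)=(6,2)$. But $S_{(8,6)}(\Sp_2(\ZZ))=0$.

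(2) When several eigenforms satisfy (H), Theorem \ref{main} bounds the sum of the $d(F)$. We do not prove that a single eigenform accounts for the whole multiplicity.

(3) By \cite[Theorem 4.2, Proposition 4.4]{A1}, (H) implies that the two lifts in \cite[Conjecture 4.5]{A1} have congruent standard Euler factors away from $p$. That conjecture asks for a congruence for every Hecke operator preserving the integral forms of higher degree, and we do not prove this.
\end{remark}

\end{document}
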